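\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\p}{\mathbf{P}}
\newcommand{\e}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The upper critical dimension of the contact process with stirring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask when the phase transition of the nearest-neighbour contact process on $\Z^d$, stirred at rate $N\geq0$, obeys the critical laws of a branching process. For $d\leq4$ we prove that it does not, whatever the value of $N$. This includes the ordinary contact process, and no critical exponent is assumed to exist. For $d\geq5$ we prove that it does, once $N$ is large. The main steps show that the triangle condition is necessary for mean-field behaviour, and that it forces the critical process to spread diffusively.
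\end{abstract}

AMS {\em subject classifications.} Primary 60K35, 82C22; Secondary 82C27, 60J80.

\section{Introduction and the main result}

In the contact process with stirring, each site of $\Z^d$ holds at most one particle. A particle dies at rate $1$. At rate $\lambda$ it sends a child to a uniformly chosen neighbouring site, and the child is lost if that site is occupied. The contents of any two neighbouring sites are swapped at rate $N$, so that $N=0$ gives the ordinary contact process. Let $\xi_t$ be the occupied set at time $t$ when $\xi_0=\{0\}$, and let $\lambda_c=\lambda_c(N)$ be the infimum of those $\lambda$ for which $\xi$ survives with positive probability.

Rapid stirring separates relatives, and so brings the system close to its mean-field approximation (De Masi, Ferrari and Lebowitz \cite{MFL}). For a process started from one particle, that approximation is a branching process.

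\begin{Theorem}[Durrett, Neuhauser, \cite{DN}]\label{DN}
For every $d\geq1$, $\lambda_c(N)\to1$ as $N\to\infty$. For fixed $\lambda>1$ the survival probability tends to $(\lambda-1)/\lambda$.
\end{Theorem}

Later work measured the error that the approximation makes in the critical value.

\begin{Theorem}[Konno \cite{Kon}; Katori \cite{Kat}; Berezin, Mytnik \cite{BM}]\label{KBM}
As $N\to\infty$, $\lambda_c(N)-1$ has order $N^{-1/3}$ if $d=1$ and order $N^{-1}\log N$ if $d=2$. If $d\geq3$, then $N(\lambda_c(N)-1)\to(G(0,0)-1)/(2d)$, where $G$ is the Green function of simple random walk.
\end{Theorem}

See \cite{LV,MS} for refinements and extensions. These theorems locate the transition. They leave open whether, for a fixed $N$, the branching process describes the transition itself. To make this question precise, put
\[
\tau_t(x)=\p[x\in\xi_t],\qquad m(t)=\e|\xi_t|,\qquad \rho(t)=\p[\xi_t\neq\emptyset],
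\]
\[
V=\int_0^\infty|\xi_t|\,dt,\qquad \chi(\lambda)=\e_\lambda V.
\]
We add a subscript $\lambda$ when needed, and write $\rho_\lambda(\infty)$ for the survival probability. The \emph{mean-field laws}, which the branching process satisfies, are
\begin{equation}\label{MF}
\begin{gathered}
\chi(\lambda_c-\eps)\asymp\eps^{-1},\qquad \rho_{\lambda_c+\eps}(\infty)\asymp\eps,\\
\p_{\lambda_c}[V>n]\asymp n^{-1/2},\qquad m_{\lambda_c}(t)\asymp1,\qquad \rho_{\lambda_c}(t)\asymp t^{-1}.
\end{gathered}
\end{equation}
Here $\asymp$ means that the ratio stays between two positive constants as $\eps\downarrow0$ or $n,t\to\infty$. The laws have long been predicted to hold exactly when $d>4$.

For $N=0$ one side of the prediction is well understood. Following Aizenman and Newman \cite{AN}, Barsky and Wu \cite{BW} derived mean-field exponents from a triangle condition. Sakai \cite{S01} verified that condition by the lace expansion, for very large $d$ and for spread-out models with $d>4$; see also \cite{HS,HH}. On the other side, the failure of (\ref{MF}) for $d=1$ is classical \cite[Chapter VI]{Lig}. Sakai's hyperscaling inequalities \cite{S02} show that for $d<4$ the mean-field exponents are incompatible with \emph{diffusive spatial spread}. That argument does not exclude (\ref{MF}) together with a faster spread, and it gives no contradiction for $d=4$.

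Our main result determines the upper critical dimension of the rapidly stirred process. Its first part needs no small parameter.

\begin{Theorem}\label{main}
\begin{description}
\item[a.] Let $d\leq4$ and $N\geq0$. Then
\[
\limsup_{\lambda\uparrow\lambda_c}\,(\lambda_c-\lambda)\chi(\lambda)=\infty,\qquad
\limsup_{n\to\infty}\sqrt n\,\p_{\lambda_c}[V>n]=\infty,
\]
and $m_{\lambda_c}(t)+t\rho_{\lambda_c}(t)$ is unbounded.
\item[b.] Let $d\geq5$. There is $N_0(d)$ such that all the laws (\ref{MF}) hold for every $N\geq N_0(d)$.
\end{description}
\end{Theorem}

Both parts rest on a characterization of mean-field behaviour. With $*$ denoting convolution on $\Z^d$, we use the triangle diagram in the form
\[
\nabla(s,t)=\int_0^s\!\!\int_0^t\|\tau_u*\tau_{u'}\|_\infty\,du'\,du,\qquad \nabla=\nabla(\infty,\infty).
\]

\begin{Theorem}\label{equiv}
For every $d\geq1$ and $N\geq0$ the following are equivalent.
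\begin{description}
\item[(A)] $\sup_{\lambda<\lambda_c}(\lambda_c-\lambda)\chi(\lambda)<\infty$.
\item[(B)] $\sup_n\sqrt n\,\p_{\lambda_c}[V>n]<\infty$.
\item[(C)] At $\lambda_c$, both $m(t)$ and $t\rho(t)$ are bounded.
\item[(D)] At $\lambda_c$, $\nabla<\infty$.
\end{description}
They imply (\ref{MF}), and also the diffusive bound
\begin{equation}\label{diff}
\sum_x|x|\,\tau_t(x)\leq C\sqrt t\qquad(\lambda=\lambda_c,\ t\geq1).
\end{equation}
\end{Theorem}

\begin{Remark}
Theorem \ref{main}a gives no rate of divergence. Logarithmic corrections are predicted for $d=4$, and different powers for $d=2,3$. We do not prove these finer statements. Nor do we prove that the law for $\rho_\lambda(\infty)$, taken alone, fails for $d\leq4$.
\end{Remark}

The heart of the proof is the implication (C)$\Rightarrow$(D). Under (C), a long connection has a positive density of times at which it passes through a single site. On the other hand, if the scale $2^j$ contributes $g_j$ to $\nabla$, then connections of total weight at least $cg_j$ split into two strands for a time of order $2^j$. We attach such a connection to the beginning of a long one, losing a factor of at most $C(1+g_0+\dots+g_j)$. The connections obtained for different $j$ are essentially distinct. Hence $\sum_jg_j/(1+g_0+\dots+g_j)$ converges, and therefore so does $\sum_jg_j$.

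To obtain (\ref{diff}), we cut paths where their first coordinate is largest, as in the classical fluctuation theory of random walks. Theorem \ref{main}b comes from a short bootstrap that uses no lace expansion. Stirring is not a monotone use of the graphical construction, so the BK and FKG inequalities are not available. Lemmas \ref{tree} and \ref{corr} take their place. Other borrowed ideas are credited where they appear.

Section \ref{sec:2} contains the graphical construction and its basic properties. Both theorems are proved in Section \ref{sec:3}.

\section{Formal definitions}\label{sec:2}

Write $|x|$ for the $\ell^1$ norm, $x\sim y$ if $|x-y|=1$, and $b=\lambda/(2d)$. We use independent Poisson processes of \emph{marks}:
\begin{enumerate}
\item deaths at each site, at rate $1$;
\item arrows from $x$ to $y$ for each ordered pair $x\sim y$, at rate $b$;
\item swaps on each edge, at rate $N$.
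\end{enumerate}
A path runs forward in time. It may follow arrows, it must cross every swap that it meets, and it must avoid deaths. We write $(x,s)\to(y,t)$ if there is a path between these points, and call the pair a \emph{connection} of duration $t-s$. For finite $S$, let $\xi^S_t$ be the set reached at time $t$ from $S\times\{0\}$. This is a Markov chain on finite sets, with generator $L$ and semigroup $P_t$, and $\xi_t^{S\cup S'}=\xi^S_t\cup\xi^{S'}_t$. Reversing time shows that $\{y:(y,s)\to(x,t)\}$ has the law of $\xi^x_{t-s}$. We refer to this as duality.

A \emph{modified process} is defined in the same way, except that the death rate may depend on the site and lies in $[1,2]$. It also satisfies duality, and it is dominated by the original process. The symbols $\tau,m,\rho$ always refer to the original process.

All these processes are dominated by branching processes with moments of every order. This justifies the generator computations, the Poisson form of Russo's formula, and the interchanges of sums and derivatives below. The usual comparisons with a branching process and with oriented percolation give $1\leq\lambda_c<\infty$. Except in Section \ref{sec:rapid}, the constants $c,C\in(0,\infty)$ may depend on $d$, $N$ and the bounds being assumed.

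The function $\tau_t$ is symmetric. The Markov property and duality give
\begin{equation}\label{basic}
\tau_{s+t}\leq\tau_s*\tau_t,\quad m(s+t)\leq m(s)m(t),\quad
\|\tau_{2t}\|_\infty\leq\min\{\|\tau_t\|_2^2,\ \rho(t)^2\}.
\end{equation}
Also $m'\leq\lambda m$, and $\tau_t\leq e^{1+2dN}\tau_{t+r}$ for $0\leq r\leq1$.

Let $\tilde\xi$ be an independent copy of $\xi$, so that $m(s+t)=\sum_z\p[\xi_s\cap\tilde\xi^z_t\neq\emptyset]$. Define
\begin{align*}
D(s,t)&=\sum_z\p\big[|\xi_s\cap\tilde\xi^z_t|=1\big],\\
D^+(s,t)&=\sum_z\e\big[\#\{(x,y)\in\xi_s\times\tilde\xi^z_t:x\sim y\};\ \xi_s\cap\tilde\xi^z_t=\emptyset\big].
\end{align*}
As $s$ increases, marks make the intersection nonempty at total rate $(b+N)D^+$. A mark can empty the intersection only if it is a single site and the mark is a death or a swap at that site. Writing $D^-$ for the total rate of these events, we get
\begin{equation}\label{balance}
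m'(s+t)=(b+N)D^+(s,t)-D^-(s,t),\qquad D\leq D^-\leq(1+2dN)D.
\end{equation}
Russo's formula gives
\begin{equation}\label{russo}
\partial_\lambda m(t)=\frac1{2d}\int_0^tD^+(s,t-s)\,ds.
\end{equation}

We shall need sharpness of the transition. The proof below follows Swart \cite{Sw}; see \cite{CS} for general additive systems.

\begin{Lemma}\label{sharp}
For $\lambda<\lambda_c$, $m(t)$ decays exponentially and $\chi(\lambda)\geq(\lambda_c-\lambda)^{-1}$. At $\lambda_c$, $m(t)\geq1$ for all $t$. Finally, $\rho_{\lambda_c+\eps}(\infty)\geq c\eps$ for $0<\eps\leq1$.
\end{Lemma}

\begin{proof}
By (\ref{basic}), $\chi<\infty$ if and only if $m(t)<1$ for some $t$, and then $m$ decays exponentially. This is an open condition, so it holds on an interval $[0,\lambda_*)$, with $1\leq\lambda_*\leq\lambda_c$. At $\lambda_*$ we have $m\geq1$, so $\chi(\lambda)\to\infty$ as $\lambda\uparrow\lambda_*$. Since $D^+(s,t)\leq2d\,m(s)m(t)$, (\ref{russo}) gives $\chi'\leq\chi^2$, and thus $\chi(\lambda)\geq(\lambda_*-\lambda)^{-1}$.

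For $\lambda<\lambda_*$ let $h_\lambda(S)=\chi(\lambda)^{-1}\int_0^\infty\e|\xi^S_t|\,dt$. Then $h_\lambda(\emptyset)=0$, $h_\lambda(\{0\})=1$, adding a site increases $h_\lambda$ by an amount in $[0,1]$, and $L_\lambda h_\lambda(S)=-|S|/\chi(\lambda)$. Take a subsequential pointwise limit $h$ as $\lambda\uparrow\lambda_*$. Then $L_{\lambda_*}h=0$. Put
\[
Q(S)=\sum_{x\in S}\sum_{y\sim x}\big(h(S\cup\{y\})-h(S)\big).
\]
At $\lambda_*$ the upward jumps of $h$, weighted by their rates, sum to at most $CQ$. The downward jumps have the same total. Now let $\lambda=\lambda_*+\eps$, so that $L_\lambda h=\eps Q/(2d)$. Using $1-e^{-u}\geq u-u^2$ for $|u|\leq1$, we find for $0<a\leq1$
\[
L_\lambda(1-e^{-ah})\geq ae^{-ah}\Big(\frac{\eps}{2d}-Ca\Big)Q.
\]
For $a=c\eps$, the process $1-e^{-ah(\xi_t)}$ is therefore a bounded submartingale. Hence $\rho_\lambda(\infty)\geq1-e^{-c\eps}$, and $\lambda_*=\lambda_c$.
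\end{proof}

\section{Proof of Theorems \ref{main} and \ref{equiv}}\label{sec:3}

The theorems follow from four propositions.

\begin{Proposition}\label{P1}
{\rm(A)} implies {\rm(B)}, and {\rm(B)} implies {\rm(C)}. Moreover {\rm(A)} implies (\ref{MF}).
\end{Proposition}

\begin{Proposition}\label{P2}
{\rm(C)} implies {\rm(D)}.
\end{Proposition}

\begin{Proposition}\label{P3}
{\rm(D)} implies {\rm(A)} and (\ref{diff}).
\end{Proposition}

\begin{Proposition}\label{P4}
If $d\geq5$ and $N\geq N_0(d)$, then {\rm(D)} holds.
\end{Proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{equiv}]
The first three propositions give Theorem \ref{equiv}, and the fourth then gives Theorem \ref{main}b. Suppose that one of (A), (B), (C) holds. Then so do (D) and (\ref{diff}). Since $m(t)\geq1$ at $\lambda_c$, the function $\tau_t$ has mass at least $1/2$ in a ball of radius $C\sqrt t$. Consequently
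\[
\|\tau_s*\tau_t\|_\infty\geq\|\tau_{s+t}\|_\infty\geq c(s+t)^{-d/2}\qquad(s+t\geq1).
\]
This is compatible with (D) only if $d\geq5$, which proves Theorem \ref{main}a.
\end{proof}

It remains to prove the propositions. We start with the two inequalities on which they depend.

\subsection{Two auxiliary inequalities}

Let $\K_t$ be the class of functions on $\Z^d$ of the form
\[
k=\int_0^t\nu_u*\tau_u\,du,\qquad \nu_u\geq0,\quad\|\nu_u\|_1\leq1.
\]
This class increases with $t$ and is closed under translations and mixtures. Put $\chi_t=\int_0^tm(u)\,du$. For $k\in\K_s$ and $k'\in\K_t$,
\begin{equation}\label{kernels}
\sum_yk(y)\leq\chi_s,\qquad \sum_yk(y)k'(y)\leq\nabla(s,t).
\end{equation}

The first inequality is a variant of the tree-graph bound of \cite{AN}. It bounds a covariance in terms of the probability of one of the two events, and so it remains useful when that event is rare.

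\begin{Lemma}\label{tree}
Consider a modified process, finite sets $S_1,S_2,S$, and a site $x$. Let $Y_t=\xi^{S_1}_t\cap\xi^{S_2}_t$ and $q(t)=\p[x\in Y_t]$. For each $t$, the number $\alpha=16(1+dN)q(t)+2q'(t)$ is nonnegative, and there is $k\in\K_t$ such that, for all $y$,
\[
\p[x\in Y_t,\ y\in\xi^S_t]\leq q(t)\sum_{w\in S}\tau_t(y-w)+\alpha\,k(y).
\]
\end{Lemma}

\begin{proof}
Let $F_s$ and $H_s$ be the conditional probabilities of $\{x\in Y_t\}$ and $\{y\in\xi^S_t\}$ given the marks up to time $s$. For a possible mark $e$, let $r_e$ be its rate and let $\Delta_e$ denote the change it would cause at time $s$. The covariance of the two events is
\[
\int_0^t\e\sum_er_e\,\Delta_eF_s\,\Delta_eH_s\,ds.
\]
A mark alters only its own one or two sites. By additivity, $|\Delta_eH_s|\leq\sum_{w\in e}\tau_{t-s}(y-w)$. So it suffices to show that $\e\sum_er_e|\Delta_eF_s|\leq\alpha/2$.

Without absolute values the sum equals $q'(t)$, because the generator commutes with the semigroup. To bound the negative parts, let $B=\{w:(w,s)\to(x,t)\}$. Then $x\in Y_t$ exactly when both $\xi^{S_1}_s$ and $\xi^{S_2}_s$ meet $B$. A mark can destroy this event only if one of the two intersections is a single site, and the mark is a death or a swap there. Such marks have total rate at most $2(2+2dN)$. Hence $\e\sum_er_e(\Delta_eF_s)^-\leq4(1+dN)q(t)$, and the claim follows from $|u|=u+2u^-$.
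\end{proof}

Apply the lemma with $x=0$ and $S_1=S_2=S=\{a\}$, and sum over $a$. By duality, the $q(t)$ add up to $\bar m(t)$, the expected size at time $t$ of the modified process started from $0$. Also $\bar m'\leq\lambda\bar m$ and $\tau_t\leq C\int_t^{t+1}\tau_u\,du$. Therefore, for $\lambda\leq\lambda_c$,
\begin{equation}\label{pair}
\sum_a\p[0\in\xi^a_t,\ y\in\xi^a_t]\leq C\bar m(t)k(y)\qquad\text{for some }k\in\K_{t+1}.
\end{equation}
For the original process, summing over $y$ gives
\begin{equation}\label{second}
\e|\xi_t|^2\leq Cm(t)\chi_{t+1}.
\end{equation}

Next we show that two special cases of the BK and FKG inequalities survive stirring, up to constants.

\begin{Lemma}\label{corr}
Let $\lambda=\lambda_c$ and suppose that $m\leq K$. For all $t$, all sites $x$ and all finite sets $S,S_1,S_2,B$,
\begin{align}
\e\big[|\xi^x_t|;\ \xi^S_t\not\subset\xi^x_t\big]&\leq C|S|\rho(t),\label{BK}\\
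\p[\xi^{S_1}_t\text{ and }\xi^{S_2}_t\text{ both meet }B]&\geq c\,\p[\xi^{S_1}_t\text{ meets }B]\;\p[\xi^{S_2}_t\text{ meets }B].\label{FKG}
\end{align}
\end{Lemma}

\begin{proof}
The pair $U_s=\xi^{S_1}_s$, $W_s=\xi^{S_2}_s\setminus\xi^{S_1}_s$ is a Markov chain. Let $\varphi,g$ be functions of at most linear growth, with $g$ increasing. Put $\varphi_r=P_r\varphi$ and $g_r=P_rg$, and write $S^{xy}$ for the set $S$ after a swap on $\{x,y\}$. We claim that if
\begin{equation}\label{cond}
b\inf_S\varphi_r(S)\geq N\sup_{S,\,x\sim y}|\varphi_r(S^{xy})-\varphi_r(S)|\qquad\text{for all }r,
\end{equation}
then
\begin{equation}\label{super}
\e[\varphi(U_t)g(W_t)]\leq\varphi_t(S_1)g_t(S_2).
\end{equation}

Compare the generator of $(U,W)$ with that of two independent processes, both applied to $\varphi_r(U)g_r(W)$. They differ only through neighbours $x\in U$, $y\in W$. Each such pair contributes to the difference
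\begin{multline*}
-b\varphi_r(U\cup\{y\})\big[g_r(W)-g_r(W\setminus\{y\})\big]-b\varphi_r(U)\big[g_r(W\cup\{x\})-g_r(W)\big]\\
+N\big[\varphi_r(U^{xy})-\varphi_r(U)\big]\big[g_r(W^{xy})-g_r(W)\big].
\end{multline*}
We have $W\setminus\{y\}\subset W^{xy}\subset W\cup\{x\}$, and $g_r$ is increasing. So the last bracket is at most the sum of the first two in absolute value. By (\ref{cond}) the contribution is nonpositive. Thus $\varphi_{t-s}(U_s)g_{t-s}(W_s)$ is a supermartingale, which proves (\ref{super}).

For (\ref{BK}), take $S_1=\{x\}$, $S_2=S$, $\varphi(U)=|U|+NK/b$ and $g(W)=1(W\neq\emptyset)$. A swap changes $\varphi_r$ by at most $K$, so (\ref{cond}) holds.

For (\ref{FKG}), let $a=b/(b+NK)$, $g(S)=1-(1-a)^{|S\cap B|}$ and $\varphi=2-g$. Now $\varphi_r\geq1$, and a swap changes $\varphi_r$ by at most $aK$. Rearranging (\ref{super}) gives
\[
g_t(S_1)g_t(S_2)\leq2\,\e[g(\xi^{S_2}_t)-g(W_t)]+\e[g(U_t)g(W_t)].
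\]
Both integrands are at most $1$, and they vanish unless $\xi^{S_1}_t$ and $\xi^{S_2}_t$ both meet $B$. Finally, $g_t(S_i)\geq a\,\p[\xi^{S_i}_t\text{ meets }B]$.
\end{proof}

\subsection{Proof of Proposition \ref{P1}}

Assume (A). We use the change of measure of Newman \cite{New}, in the entropic form of \cite{DM,Hut}. Let $1/2\leq\lambda<\lambda_c\leq\lambda'$. Record the whole history of $\xi$, including suppressed births. Birth attempts occur at rate $\lambda|\xi_t|$, so the relative entropy of $\p_\lambda$ with respect to $\p_{\lambda'}$ is
\[
\big(\lambda\log(\lambda/\lambda')+\lambda'-\lambda\big)\chi(\lambda)\leq(\lambda'-\lambda)^2\chi(\lambda).
\]
Relative entropy bounds $(\sqrt{\p_\lambda[E]}-\sqrt{\p_{\lambda'}[E]})^2$ for every event $E$. Hence
\begin{equation}\label{entropy}
\p_{\lambda'}[V>n]\leq2\chi(\lambda)/n+2(\lambda'-\lambda)^2\chi(\lambda).
\end{equation}
The choice $\lambda'=\lambda_c$, $\lambda=\lambda_c-n^{-1/2}$ gives (B).

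Assume (B), and let $\lambda=\lambda_c$. For $T\geq1$ put $V_T=\int_0^T|\xi_t|\,dt$. Since $\chi_{T+1}\leq C\chi_T$, (\ref{second}) and the Cauchy--Schwarz inequality give $\e V_T^2\leq C'T\chi_T^2$. With $n=2C'T\chi_T$,
\[
\chi_T/2\leq\e[V_T-V_T^2/n]\leq\e[V\wedge n]\leq C\sqrt n.
\]
So $\chi_T\leq CT$. By (\ref{basic}),
\[
\sqrt{m(T)}\leq\frac1T\int_0^T\sqrt{m(s)m(T-s)}\,ds\leq\chi_T/T,
\]
and $m$ is bounded.

For $\rho$ we use the recursion of Kozma and Nachmias \cite{KN}. If $V\leq\eps t^2$, then $|\xi_s|\leq\eps t$ for some $s\in[t,2t]$. The strong Markov property at the first such time gives
\[
\rho(3t)\leq\frac{C}{t\sqrt\eps}+\eps t\rho(t)^2.
\]
Take $\eps=1/(6a)$ with $a$ large. Then $t\rho(t)\leq a$ implies $3t\rho(3t)\leq3C\sqrt{6a}+a/2\leq a$. Induction from $t=1$ and the monotonicity of $\rho$ give (C).

Finally assume (A) again. The upper bound on $\rho_{\lambda_c+\eps}(\infty)$ follows from (\ref{entropy}), with $\lambda=\lambda_c-\eps$, $\lambda'=\lambda_c+\eps$ and $n\to\infty$. By Lemma \ref{sharp}, only two lower bounds in (\ref{MF}) remain. First, $\rho(t)\geq m(t)^2/\e|\xi_t|^2\geq c/t$ for $t\geq1$. Second, $V'=V_{2T}-V_T$ has mean at least $T$ and second moment at most $CT^3$, and it is nonzero with probability at most $C/T$. Hence $\e[V';V'>cT^2]\geq T/2$, and the Cauchy--Schwarz inequality gives $\p[V>cT^2]\geq c'/T$. \qed

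\subsection{Proof of Proposition \ref{P2}}

Throughout this section $\lambda=\lambda_c$, $m(t)\leq K$ and $t\rho(t)\leq K$. By (\ref{second}), $\e|\xi_t|^2\leq C(t+1)$. Put
\[
g_j=4^j\|\tau_{2^j}\|_2^2,\qquad G_j=1+g_0+\dots+g_j.
\]
By (\ref{basic}) we have $\|\tau_u*\tau_{u'}\|_\infty\leq K\|\tau_{u\vee u'}\|_\infty$ and $\|\tau_u\|_\infty\leq4K^2u^{-2}$. Also $\|\tau_u\|_\infty\leq K4^{-i}g_i$ for $u\geq2^{i+1}$. Therefore
\begin{equation}\label{partial}
\nabla(2^j,\infty)\leq2K\int_0^{2^j}u\|\tau_u\|_\infty\,du+K2^j\int_{2^j}^\infty\|\tau_u\|_\infty\,du\leq CG_j.
\end{equation}

Suppose, for a contradiction, that $G_j\to\infty$. Then $\sum_jg_j/G_j=\infty$, because $\sum_{i<j\leq l}g_j/G_j\geq1-G_i/G_l$. Call $j\geq3$ \emph{regular} if $g_j\geq g_{j-3}/2$ and $g_j\geq2^{-j}$. Any other $j\geq3$ satisfies $g_j/G_j\leq\frac12g_{j-3}/G_{j-3}+2^{-j}$. Comparing partial sums, we get
\begin{equation}\label{dini}
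\sum_{j\text{ regular}}g_j/G_j=\infty.
\end{equation}

We write $o=(0,0)$ for the space-time origin. In this section $z$ is a space-time point, and $dz$ is the product of counting measure and Lebesgue measure. A time $s$ is a \emph{cut time} of a connection $z'\to z$ if there is exactly one site $y$ with $z'\to(y,s)\to z$.

\subsubsection*{Connections with a long interval free of cut times}

Let $\eta\in(0,1/2]$ and $\Lambda\geq1$ be constants, to be fixed shortly. For regular $j$ put
\[
v=v_j=2^{j-2},\qquad I_j=[(1-\eta)v,\,v].
\]
Fix an ordering of $\Z^d$. Divide $\xi_v$ into \emph{families} $A_i$, $i\in\xi_{(1-\eta)v}$, by assigning each $x\in\xi_v$ to the first such $i$ with $(i,(1-\eta)v)\to(x,v)$. If $|\xi_v|>\Lambda v$, replace all the families by empty sets. Let $A=\bigcup_iA_i$. Give each family one of two colours by independent fair coins, and let $S_1,S_2$ be the two colour classes of $A$. For $t\geq v$, let $Y_t$ be the set of sites reached at time $t$ from both $S_1\times\{v\}$ and $S_2\times\{v\}$. Put $\beta(t)=\e|Y_t|\leq K$.

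The purpose of this construction is the following fact:
\begin{equation}\label{nocut}
\text{if }x\in Y_t\text{ and }(x,t)\to z,\text{ then }o\to z\text{ has no cut time in }I_j.
\end{equation}
Indeed, there are $y_1\in S_1$ and $y_2\in S_2$ with $o\to(y_l,v)\to z$. Suppose that $s\in I_j$ is a cut time, with corresponding site $w$. Then $(y_1,v)$ and $(y_2,v)$ both have the same ancestors in $\xi_{(1-\eta)v}$ as $(w,s)$ does. So they belong to the same family, which is impossible.

\begin{Lemma}\label{bubble}
The constants $\eta,\Lambda$ can be chosen so that, for every large regular $j$, there is $t\in[3v,4v]$ with the following properties. First, $\beta(t)\geq cg_j$. Second, there are $k_x\in\K_{4v}$ and $\alpha_x\geq0$ such that
\begin{equation}\label{Ypair}
\p[x\in Y_t,\ y\in\xi_t]\leq\alpha_xk_x(y)\quad\text{for all }x,y,\qquad\sum_x\alpha_x\leq C\beta(t).
\end{equation}
\end{Lemma}

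\begin{proof}
Let $t\in[3v,4v]$ be arbitrary for now. Put $B^x=\{y:(y,2v)\to(x,t)\}$. For finite $S$, let $f_x(S)$ be the conditional probability, given $B^x$, of a path from $S\times\{v\}$ to $B^x\times\{2v\}$. This function is increasing and subadditive. Applying (\ref{FKG}) to the marks in $[v,2v]$ gives
\[
\p[x\in Y_t]\geq c\,\e[f_x(S_1)f_x(S_2)].
\]
Average first over the colours. Each $f_x(S_l)$ has mean at least $f_x(A)/2$. Recolouring $A_i$ changes it by at most $f_x(A_i)$, so by the Efron--Stein inequality its variance is at most $\frac14\sum_if_x(A_i)^2$. Hence
\begin{equation}\label{betalow}
\beta(t)\geq\frac c4\Big(\sum_x\e f_x(A)^2-\sum_x\e\sum_if_x(A_i)^2\Big).
\end{equation}
We estimate the two sums. Note that $v^2\|\tau_{4v}\|_2^2=g_j/16$, and that regularity gives $\|\tau_{v/2}\|_2^2\leq128\|\tau_{4v}\|_2^2$.

For the first sum,
\[
0\leq\tau_t(x)-\e f_x(A)\leq\sum_w\p[w\in\xi_v,\ |\xi_v|>\Lambda v]\,\tau_{t-v}(x-w).
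\]
The $\ell^2$ norm of the right side is at most $(\Lambda v)^{-1}\e|\xi_v|^2\,\|\tau_{t-v}\|_2\leq C\Lambda^{-1}\|\tau_{v/2}\|_2$. On the other hand $\|\tau_t\|_2\geq\|\tau_{4v}\|_2/K$. So we can fix $\Lambda$ such that $\sum_x(\e f_x(A))^2\geq\|\tau_{4v}\|_2^2/(4K^2)$. Now $f_x(A)=0$ unless both $\xi_v$ and $B^x$ are nonempty, an event of probability at most $K^2/v^2$. By the Cauchy--Schwarz inequality,
\[
\sum_x\e f_x(A)^2\geq\frac{v^2}{K^2}\sum_x(\e f_x(A))^2\geq cg_j.
\]

For the second sum, a union bound gives
\[
f_x(A_i)^2\leq|A_i|\,|B^x|\,\|\tau_v\|_\infty\sum_{w\in A_i}\sum_{y\in B^x}\tau_v(y-w).
\]
For each $y$ we have $\sum_x\e[|B^x|;y\in B^x]=\e|\xi_{t-2v}|^2\leq Cv$. If $\eta v\geq1$, then $\e\sum_i|A_i|^2\leq K\,\e|\xi_{\eta v}|^2\leq C\eta v$. So the second sum is at most
\[
C\eta v^2\|\tau_v\|_\infty\leq C\eta v^2\|\tau_{v/2}\|_2^2\leq C\eta g_j.
\]
Fix $\eta$ small. Then (\ref{betalow}) gives $\beta\geq cg_j$ on all of $[3v,4v]$, for large regular $j$.

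If $\beta'>\beta$ held throughout this interval, we would have $K\geq e^v\beta(3v)\geq ce^v2^{-j}$, which is false for large $j$. So we may choose $t\in[3v,4v]$ with $\beta'(t)\leq\beta(t)$.

Condition on the colours and the marks up to time $v$, and apply Lemma \ref{tree} with $S=\xi_v$ over the time interval $[v,t]$. Its first term vanishes unless $|\xi_v|\leq\Lambda v$. In that case (\ref{basic}) gives
\[
1_{\xi_v}*\tau_{t-v}\leq\frac1v\int_0^v(1_{\xi_v}*\tau_{t-v-u})*\tau_u\,du,
\]
which is $\Lambda K$ times a member of $\K_v$. Taking expectations, we obtain (\ref{Ypair}) with $\sum_x\alpha_x\leq C\beta(t)+2\beta'(t)\leq C\beta(t)$.
\end{proof}

\subsubsection*{Connections with cut times on all scales}

From now on $\eta$ is fixed. Let $0<r_0\leq T\leq R$. Call a connection starting at time $s$ \emph{good} if its duration lies in $[T,R]$ and, for each $r\in[r_0,T]$, every closed subinterval of $[s,s+r]$ of length $\eta r$ contains a cut time. Put
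\[
\Gamma(r_0,T,R)=\int\p[o\to z\text{ and this connection is good}]\,dz.
\]

\begin{Lemma}\label{good}
There are constants $n$, $C_1$ and $c_1>0$ with the following property. Let $0<r_i\leq T_i$, $1\leq i\leq n$, be such that the intervals $[\eta r_i,C_1T_i]$ are disjoint. Then $\Gamma(r_i,T_i,R)\geq c_1R$ for some $i$ and some $R\geq T_i$.
\end{Lemma}

\begin{proof}
We first show that cut times have positive density. The martingale $s\mapsto\e[|\xi_t|\mid\xi_s]$ has jumps of size at most $K$. By (\ref{balance}), the expected sum of its absolute jumps, weighted by their rates, is at most $2D^-(s,t-s)+m'(t)$. Since $\e|\xi_t|^2\geq m(t)^2/\rho(t)$ and $m\geq1$, it follows that
\[
\frac tK-K^2\leq{\rm Var}|\xi_t|\leq C\int_0^tD(s,t-s)\,ds+Ktm'(t).
\]
Integrate over $t\leq R$ and use $\int_0^Rtm'(t)\,dt\leq KR$. For some $\kappa\in(0,1)$ and all large $R$ we get
\begin{equation}\label{density}
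\int_{\Z^d\times[0,R]}\e\big[{\rm Leb}\{\text{cut times}\};\ o\to z\big]\,dz=\iint_{s+t\leq R}D(s,t)\,ds\,dt\geq\kappa R^2.
\end{equation}

A \emph{gap} of a connection is a maximal interval of its lifetime containing no cut time. For $I\subset(0,\infty)$ let
\[
\mu(I)=R^{-2}\int_{\Z^d\times[0,R]}\e\big[\text{total length of the gaps whose length is in }I;\ o\to z\big]\,dz.
\]
This measure has total mass at most $K$. So there is $i$ with $\mu([\eta r_i,C_1T_i])\leq K/n$. We use the parameters $(r_i,T_i,R)$ in the definition of goodness.

Let $s$ be a cut time of $o\to z$, with corresponding site $y$. After time $s$, the connections $o\to z$ and $(y,s)\to z$ have the same cut times. Suppose that the second one is not good. Then either $s$ is within $T_i$ of the final time, or $s$ precedes a gap of some length $\ell\geq\eta r_i$ by at most $\min(T_i,\ell/\eta)$. Such times contribute to (\ref{density}) at most
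\[
KRT_i+R^2\int_{[\eta r_i,\infty)}\min\Big(\frac{T_i}\ell,\frac1\eta\Big)\mu(d\ell)\leq KRT_i+R^2\Big(\frac K{C_1}+\frac K{\eta n}\Big).
\]
Take $C_1=6K/\kappa$, $n\geq6K/(\eta\kappa)$, and $R$ large compared with all the $T_i$. The bound is then at most $\kappa R^2/2$. By the Markov property, the remaining cut times contribute at most $\chi_R\,\Gamma(r_i,T_i,R)$. Since $\chi_R\leq KR$, the lemma holds with $c_1=\kappa/(2K)$.
\end{proof}

\subsubsection*{Joining the two kinds of connection}

Let $\Lambda_1>4$ be a constant to be fixed below, and let $M$ be arbitrarily large. None of the constants will depend on $M$. By (\ref{dini}), we can choose finite sets $J_1,\dots,J_n$ of large regular indices, each with $\sum_{j\in J_i}g_j/G_j\geq M$. We take them so far apart that Lemma \ref{good} applies with
\[
r_i=\min_{j\in J_i}v_j,\qquad T_i=\Lambda_1\max_{j\in J_i}v_j.
\]
Fix the $i$ and $R$ given by that lemma, and write $J=J_i$.

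Let $j\in J$ and $v=v_j$, and take $t$ from Lemma \ref{bubble}. Let $Z_j(z)$ be the number of $x\in Y_t$ such that
\begin{enumerate}
\item[(i)] $(x,t)\to z$, and this connection is good;
\item[(ii)] every site of $\xi_{\Lambda_1v}$ is reached at time $\Lambda_1v$ from $(x,t)$.
\end{enumerate}

Without condition (ii), $\int\e Z_j\,dz$ would be at least $c_1R\beta(t)$, by independence. A good connection from $(x,t)$ ends at a time in $[\Lambda_1v,\Lambda_1v+R]$. By the Markov property at times $t$ and $\Lambda_1v$, and by (\ref{BK}), condition (ii) therefore removes at most
\[
KR\cdot C\rho(\Lambda_1v-t)\,\e\big[|Y_t|\,|\xi_t|\big]\leq\frac{CR\beta(t)}{\Lambda_1-4}.
\]
Here we used $\e[|Y_t||\xi_t|]\leq Cv\beta(t)$, which follows from (\ref{Ypair}) and (\ref{kernels}). Fix $\Lambda_1$ so large that
\[
\int\e Z_j\,dz\geq c_1R\beta(t)/2.
\]

For the second moment we keep only the requirement $(x,t)\to z$, with duration at most $R$. By duality, (\ref{Ypair}), (\ref{pair}), (\ref{kernels}) and (\ref{partial}),
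\begin{align*}
\int\e Z_j^2\,dz&\leq\sum_{x,y}\p[x\in Y_t,\ y\in\xi_t]\int_0^R\sum_a\p[x\in\xi^a_u,\ y\in\xi^a_u]\,du\\
&\leq CR\beta(t)\nabla(4v,\infty)\leq CR\beta(t)G_j.
\end{align*}
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{mass}
\int\p[Z_j(z)>0]\,dz\geq cR\beta(t)/G_j\geq cRg_j/G_j.
\end{equation}

These events have bounded overlap. Suppose that $Z_j(z)>0$, and let $x$ satisfy (i) and (ii). Let $j'\in J$ have $v_{j'}\geq2\Lambda_1v_j$. Then $I_{j'}$ begins no earlier than $\Lambda_1v_j$, and it is a subinterval of $[t,t+v_{j'}]$ of length $\eta v_{j'}$. By (i), it contains a cut time of $(x,t)\to z$. By (ii), this is also a cut time of $o\to z$. So $Z_{j'}(z)=0$ by (\ref{nocut}), whatever the colours are.

Thus at most $2+\log_2\Lambda_1$ of the variables $Z_j(z)$, $j\in J$, are positive. If one of them is, then $o\to z$ and $z\in\Z^d\times[0,2R]$. Summing (\ref{mass}) over $J$, we obtain
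\[
cRM\leq(2+\log_2\Lambda_1)\cdot2KR.
\]
This is false for large $M$. Hence $G_j$ is bounded, and (D) follows from (\ref{partial}). \qed

\subsection{Proof of Proposition \ref{P3}}

Under (D), a forward cluster and a backward cluster can be made to meet at a single site, at a bounded cost.

\begin{Lemma}\label{junction}
Assume {\rm(D)}. There are $\delta,c>0$ such that, for every modified process with $\lambda\leq\lambda_c$ and all $s,t\geq0$,
\[
\sum_{a,z}\p\big[\xi^a_{s+\delta}\cap\tilde\xi^z_t=\{0\}\big]\geq c\,\bar m(s)\bar m(t).
\]
\end{Lemma}

\begin{proof}
Let $\Phi(A,B)=\sum_{y\in A}\sum_{y'\in B}2^{-|y-y'|}$. By duality,
\[
\sum_{a,z}\p[0\in\xi^a_s\cap\tilde\xi^z_t]=\bar m(s)\bar m(t).
\]
By (\ref{pair}) and (\ref{kernels}),
\[
\sum_{a,z}\e\big[\Phi(\xi^a_s,\tilde\xi^z_t);\ 0\in\xi^a_s\cap\tilde\xi^z_t\big]\leq C\nabla_{\lambda_c}\bar m(s)\bar m(t).
\]
So, for some constant $\Phi_0$, at least half of the first sum comes from pairs of sets with $\Phi\leq\Phi_0$. It remains to show that $\p[\xi^A_\delta\cap B=\{0\}]\geq c$ whenever $0\in A\cap B$ and $\Phi(A,B)\leq\Phi_0$.

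Let $E$ be the event that during $[0,\delta]$ no arrow or swap touches $A\cap B$, there is no death at $0$, and there is a death at every other site of $A\cap B$. Since $|A\cap B|\leq\Phi_0$, we have $\p[E]\geq c(\delta)>0$. On $E$, we have $\xi^A_\delta\cap B=\{0\}$ unless a chain of arrows and swaps, none touching $A\cap B$, leads from $A\setminus B$ to $B$. These marks are independent of $E$. For small $\delta$, the expected number of such chains is at most
\[
\sum_{y\in A\setminus B}\ \sum_{y'\in B}\ \sum_{l\geq|y-y'|}(2d(b+N)\delta)^l\leq C\delta\Phi_0\leq1/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
For the original process, Lemma \ref{junction} says that $D(s+\delta,t)\geq cm(s)m(t)$. By (\ref{russo}) and (\ref{balance}), for $1/2\leq\lambda<\lambda_c$,
\[
2d(b+N)\chi'(\lambda)\geq\int_0^\infty\!\!\int_0^\infty\big(D(s,t)+m'(s+t)\big)\,ds\,dt\geq c\chi^2-\chi.
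\]
Since $\chi\to\infty$ as $\lambda\uparrow\lambda_c$, we get $\chi'\geq c\chi^2$ near $\lambda_c$. Integration gives (A). By Proposition \ref{P1}, $m\leq K$ at $\lambda_c$ for some $K$.

Now let $\lambda=\lambda_c$. Let $H(s)$ be the expected number of sites reached at time $s$ from the origin by paths that stay in the half-space $\{x_1\leq0\}$. We claim that
\begin{equation}\label{half}
\int_0^TH(s)\,ds\leq C\sqrt T.
\end{equation}

For $\ell\in\Z$ and $\zeta\in[0,1]$, consider the modified process with death rate $1$ on $\{x_1<\ell\}$, $1+\zeta$ on $\{x_1=\ell\}$, and $2$ on $\{x_1>\ell\}$. Denote its law by $\p_{\ell,\zeta}$. Fix $t>\delta$ and put $F(\ell,\zeta)=\e_{\ell,\zeta}|\xi_t|\in[0,K]$. Since $F(\ell,1)=F(\ell-1,0)$, the sum of the nonnegative differences $F(\ell,0)-F(\ell,1)$ telescopes. By Russo's formula,
\[
K\geq\sum_\ell\big(F(\ell,0)-F(\ell,1)\big)=\int_0^1\!\!\int_0^t\sum_{x,z}\p_{x_1,\zeta}\big[\xi^0_s\cap\tilde\xi^z_{t-s}=\{x\}\big]\,ds\,d\zeta.
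\]
Translate each term by $-x$ and apply Lemma \ref{junction}. With $\bar m_\zeta(s)=\e_{0,\zeta}|\xi_s|$, this gives
\[
K\geq c\int_0^1\!\!\int_\delta^t\bar m_\zeta(s-\delta)\,\bar m_\zeta(t-s)\,ds\,d\zeta.
\]
The site $(-1,0,\dots,0)$ is occupied at time $1$ with probability at least $c$, and there are no extra deaths in $\{x_1\leq-1\}$. So $\bar m_\zeta(s+1)\geq cH(s)$. It follows that $\int_0^uH(s)H(u-s)\,ds\leq C$ for all $u$. Integrating over $u\leq2T$ proves (\ref{half}).

Let $l\geq1$. A path from the origin that ends in $\{x_1\geq l\}$ first enters this set through an arrow or a swap, from some site $y$ with $y_1=l-1$. Summing over the possible marks,
\[
\sum_{x:\,x_1\geq l}\tau_T(x)\leq(b+N)K\int_0^T\sum_{y:\,y_1=l-1}\p\big[(0,0)\to(y,s)\text{ inside }\{x_1\leq y_1\}\big]\,ds.
\]
By time reversal and translation, the sum of the last probability over all $y\in\Z^d$ is $H(s)$. Summing over $l$ and using (\ref{half}), we get $\sum_x\max(x_1,0)\tau_T(x)\leq C\sqrt T$. The symmetries of the lattice now give (\ref{diff}).
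\end{proof}

\subsection{Proof of Proposition \ref{P4}}\label{sec:rapid}

We play the first inequality in (\ref{basic}) against an approximate converse. Such a strategy has been used by Duminil-Copin and Panis to avoid the lace expansion in other models; see \cite{DMPS} and the references there. Here it leads to a recursion for Fourier transforms.

Let $d\geq5$. In this section, constants depend only on $d$. By Theorem \ref{DN} we may assume that $\lambda_c\leq2$. The forward equation shows that $\tau_t$ is at most $e^{(\lambda-1)t}$ times the kernel of a random walk with rate $N+b$ per edge. Hence
\begin{equation}\label{short}
\|\tau_t\|_\infty\leq C(1+Nt)^{-d/2}\qquad\text{if }t\leq1\text{ and }\lambda\leq2,\text{ or if }\lambda=0.
\end{equation}

\begin{Lemma}\label{boot}
If $C_0$ is large enough, the following holds for $N\geq N_0(d,C_0)$ and $\lambda<\lambda_c$. If
\[
m(t)\leq3\quad\text{and}\quad\|\tau_t\|_\infty\leq2C_0(1+Nt)^{-9/4}\qquad\text{for all }t,
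\]
then
\begin{equation}\label{improved}
m(t)\leq2\quad\text{and}\quad\|\tau_t\|_\infty\leq C_0(1+Nt)^{-9/4}\qquad\text{for all }t.
\end{equation}
\end{Lemma}

\begin{proof}
The constants $c,C$ below do not depend on $C_0$. Let $\delta=N^{-1/2}$. Let $p$ be the law at time $\delta$ of the random walk with rate $N$ per edge, and let $U$ be the uniform distribution on $\{|x|\leq1\}$.

\medskip
\emph{Step 1: a converse to (\ref{basic}).} We show that, with $\eps=CC_0N^{-1/8}\geq\delta$,
\begin{equation}\label{reverse}
\tau_{s+\delta+t}\geq e^{-\delta}\,\tau_s*p*\tau_t-\eps\,U*U*\tau_s*p*\tau_t.
\end{equation}
Fix a site $z$. Put $A=\xi_s$ and $B=\{y:(y,s+\delta)\to(z,s+\delta+t)\}$. Let $\sigma$ be the permutation generated by the swaps in $[s,s+\delta]$. Let $M$ count those $x\in A$ with $\sigma x\in B$ whose trajectory under the swaps meets no death. Then
\[
\tau_{s+\delta+t}(z)\geq\e M-\e[M(M-1)],\qquad\e M=e^{-\delta}(\tau_s*p*\tau_t)(z).
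\]
Liggett's inequality for symmetric exclusion \cite[Proposition VIII.1.7]{Lig} states that $\p[\sigma x\in B,\sigma y\in B]\leq\p[\sigma x\in B]\,\p[\sigma y\in B]$ for $x\neq y$ and any fixed set $B$. Thus
\[
\e[M(M-1)]\leq\sum_{x,x',y,y'}\p[x,y\in A]\,p(x'-x)\,p(y'-y)\,\p[x',y'\in B].
\]
Since $\partial_s\tau_s\leq CN\,U*\tau_s$, Lemma \ref{tree} gives
\[
\p[x,y\in A]\leq C(U*\tau_s)(x)\big(\tau_s(y)+Nk_x(y)\big),\qquad k_x\in\K_s,
\]
and similarly for $B$. By the hypothesis and the bound $\|p\|_\infty\leq C(N\delta)^{-d/2}$,
\[
\|\tau_u*p*\tau_{u'}\|_\infty\leq CC_0\big(N(\delta+u+u')\big)^{-9/4}.
\]
In the sum over $y,y'$, each of $u,u'$ is either fixed or integrated against $N$ times Lebesgue measure. In every case the result is at most $CC_0(N\delta)^{-1/4}$. This proves (\ref{reverse}).

Summing (\ref{reverse}) over space gives $m(s+\delta+t)\geq(1-2\eps)m(s)m(t)$. If $(1-2\eps)m(t)\geq1$ for some $t$, then $m$ could not tend to zero, contrary to Lemma \ref{sharp}. So, for large $N$,
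\[
m\leq(1-2\eps)^{-1}\leq2.
\]

\medskip
\emph{Step 2: Fourier transforms.} Let $t_n=(2^n-1)\delta$, so that $t_{n+1}=2t_n+\delta$. For $k\in[-\pi,\pi]^d$ let $\phi_n(k)=\hat\tau_{t_n}(k)/m(t_n)$, which is real. Note that $m(t_{n+1})\leq m(t_n)^2/(1-2\eps)$. Take $s=t=t_n$ in (\ref{reverse}), multiply by $1\mp\cos(k\cdot z)$, and sum over $z$. We obtain
\[
1\mp\phi_{n+1}\geq(1-2\eps)\Big(e^{-\delta}(1\mp\phi_n^2\hat p)-\eps(1\mp\phi_n^2\hat p\,\hat U^2)\Big).
\]
Here $\hat p(k)=\exp(-2N\delta\sum_i(1-\cos k_i))$ and $N\delta\geq1$. So $1-\hat U^2\leq C(1-\hat p)$, and hence $1-\phi_n^2\hat p\,\hat U^2\leq C(1-\phi_n^2\hat p)$. The two choices of sign together give, for large $N$,
\[
1-|\phi_{n+1}|\geq(1-C\eps)(1-\phi_n^2\hat p)\geq0.999\,(1-\phi_n^2\hat p).
\]
Thus $y_n=1-|\phi_n|$ satisfies
\[
y_1\geq c\min(1,N\delta|k|^2),\qquad y_{n+1}\geq0.999\,y_n(2-y_n).
\]
The map $y\mapsto0.999\,y(2-y)$ is increasing on $[0,1]$. It is at least $1.95\,y$ for $y\leq1/25$, and its iterates from $1/25$ increase to a limit above $0.99$. Therefore
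\begin{equation}\label{fourier}
|\phi_n(k)|\leq\tfrac1{100}\qquad\text{whenever}\quad1.95^n\min(1,N\delta|k|^2)\geq C.
\end{equation}

\medskip
\emph{Step 3: decay.} Put $a_n=\|\tau_{t_n}\|_2^2$. By (\ref{basic}) and Parseval's identity, $a_{n+1}\leq4(2\pi)^{-d}\int\hat\tau_{t_n}^4\,dk$. Split the integral according to (\ref{fourier}). For $n\geq n_1(d)$ this gives
\[
a_{n+1}\leq\frac{a_n}{500}+C(1.95^nN\delta)^{-d/2}\leq\frac{a_n}{500}+C(2^nN\delta)^{-9/4},
\]
because $d\geq5$ and $1.95^{5/2}>2^{9/4}$. For large $N$ we have $t_{n_1}\leq1$, so (\ref{short}) gives $a_n\leq C(2^nN\delta)^{-9/4}$ for $1\leq n\leq n_1$. By induction, such a bound holds for all $n\geq1$.

Given $t\geq1$, choose $n\geq1$ with $2t_n\leq t\leq6t_n$. By (\ref{basic}),
\[
\|\tau_t\|_\infty\leq2a_n\leq C(1+Nt)^{-9/4}.
\]
For $t\leq1$ use (\ref{short}). Since $C$ does not depend on $C_0$, the lemma follows.
\end{proof}

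\begin{proof}[Proof of Proposition \ref{P4}]
Take $C_0$ so large that Lemma \ref{boot} applies and, by (\ref{short}), that (\ref{improved}) holds at $\lambda=0$. On compact subsets of $[0,\lambda_c)$, the exponential decay in Lemma \ref{sharp} is uniform, by monotonicity in $\lambda$. Hence $\sup_tm(t)$ and $\sup_t(1+Nt)^{9/4}\|\tau_t\|_\infty$ are continuous on $[0,\lambda_c)$. By Lemma \ref{boot}, the set of $\lambda$ in this interval for which (\ref{improved}) holds is both open and closed. So it is the whole interval. By continuity in $\lambda$ at each fixed $t$, (\ref{improved}) also holds at $\lambda_c$. Therefore
\[
\nabla\leq2C_0\int_0^\infty\!\!\int_0^\infty\big(1+N(s\vee t)\big)^{-9/4}\,ds\,dt<\infty.\qedhere
\]
\end{proof}

\end{document}
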